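\documentclass[reqno,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Sharp $L^p\to L^q$ Bounds for Maximal Functions\\ Associated to Cinematic Families of Plane Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Zahl proved $L^p\to L^p$ bounds, with a $\delta^{-\eps}$ loss, for maximal averages over thickened curves from a cinematic family. We find the $L^p\to L^q$ norms of these operators up to constant factors, outside a critical set of exponents where a loss is unavoidable in general. For averages over the curves themselves, with at least two output variables, we find the exact range of $L^p\to L^q$ boundedness, including all endpoints. Both results follow from a testing theorem for arbitrary measures on the family. Its main ingredient is a sharp two-ends Furstenberg inequality for curves of any order.
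\end{abstract}

\section{Introduction}
This paper concerns the $L^p\to L^q$ behavior of maximal averages over plane curves. The best understood example is the local circular maximal function
\[
Bf(x)=\sup_{1\le r\le2}\int_{|y-x|=r}|f|.
\]
Bourgain \cite{Bour} showed that $B$ is bounded on $L^p(\RR^2)$ for $p>2$. Schlag \cite{Sch} proved that $B\colon L^p\to L^q$ when $(\frac1p,\frac1q)$ is interior to the triangle with vertices $(0,0)$, $(\frac12,\frac12)$, $(\frac25,\frac15)$; see also \cite{SS}. Lee \cite{Lee} obtained the open edges, and the strong type bound at $(\frac25,\frac15)$ is a recent theorem of Lee and Zhao \cite{LZ}.

Other examples are the Kakeya maximal function \cite{Cor}, Wolff's circular maximal function \cite{Wolff}, and the elliptic maximal function \cite{Erd,LLO}. Zahl \cite{Zahl} placed all of these in one framework and found the sharp range of their $L^p\to L^p$ estimates. We solve the $L^p\to L^q$ problem in that framework.

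\subsection{The setup}
Let $m>s\ge1$ be integers and put $d=m-s$. Let $\mathcal C$ be an $m$-dimensional manifold, $\mathcal I$ an open interval, and $h\colon\mathcal C\times\mathcal I\to\RR$ a smooth function. Write
\[
\cJ^j_t(u)=\big(h(u;t),\partial_th(u;t),\dots,\partial_t^jh(u;t)\big).
\]
We make the same two assumptions as \cite{Zahl}. First, the family is \emph{cinematic}: each map $\cJ_t^{m-1}$ is a local diffeomorphism. Second, we are given a smooth submersion $\Phi\colon\mathcal C\to\RR^d$ that is \emph{transverse} to $h$: the derivative $D\Phi$ is injective on $\ker D\cJ^s_t$ at every point.

Fix a compact set $\mathcal C_0\subset\mathcal C$ and a compact interval $I_0\subset\mathcal I$, both with non-empty interior. Let $\gamma_u$ be the graph of $h(u;\cdot)$ over $I_0$, and let $\gamma_u^\delta$ be its $\delta$ neighborhood. For $v\in\Phi(\mathcal C_0)$, define
\[
M_\delta f(v)=\sup_{u\in\mathcal C_0\cap\Phi^{-1}(v)}\frac1\delta\int_{\gamma_u^\delta}|f|,\qquad
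Mf(v)=\sup_{u\in\mathcal C_0\cap\Phi^{-1}(v)}\int_{\gamma_u}|f|.
\]

\subsection{Kakeya-type maximal functions}
The main theorem of \cite{Zahl} states that $\|M_\delta\|_{L^p\to L^p}\lesssim_\eps\delta^{-\eps}$ for $p\ge s+1$. To state our extension, set
\[
\beta_n=\frac1{s+n}\Big(\frac{s+n+1}p-1-\frac{n(n+1)}{2q}\Big)\quad(0\le n<d),\qquad \beta_d=\frac1p-\frac dq,
\]
and let $\beta(p,q)=\max(0,\beta_0,\dots,\beta_d)$. Call $(p,q)$ \emph{critical} if $q\le p$ and either $p=s+1$, or $d=1$ and $s+1\le p<\infty$.

\begin{thm}\label{thmKakeya}
Let $1\le p,q\le\infty$, and suppose that $(p,q)$ is not critical. Then for all small $\delta>0$,
\[
\|M_\delta\|_{L^p\to L^q}\sim\delta^{-\beta(p,q)}.
\]
\end{thm}

At critical exponents $\beta=0$, and Zahl's theorem is recovered by letting $q\searrow p$ and using H\"older's inequality. These exponents have to be excluded. When $p=s+1$ the norm is at least $c(\log1/\delta)^{s/(s+1)}$ (see Appendix \ref{appEx}), and when $d=1$ Besicovitch sets rule out a uniform bound in general \cite{Zahl}. We do not determine the exact rate of growth at critical exponents.

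\subsection{Bourgain-type maximal functions}
For $d=2$ and translation invariant families, Zahl showed that $M$ is bounded on $L^p$ when $p>s+1$. His proof uses a local smoothing estimate of Chen, Guo, and Yang \cite{CGY}, who later extended that estimate to variable coefficients. We obtain all of the exponents for which $M$ is bounded.

\begin{thm}\label{thmBourgain}
Let $d\ge2$ and $1\le p,q\le\infty$. Then $M$ is bounded from $L^p$ to $L^q$ if and only if
\[
p>s+1,\qquad q\le dp,\qquad\text{and}\qquad \frac{s+n+1}p\le1+\frac{n(n+1)}{2q}\quad\text{for }1\le n<d.
\]
\end{thm}

In the $(\frac1p,\frac1q)$ plane, the lower boundary of this region is the broken line through the points
\begin{equation}\label{vertices}
V_n=\frac2{2s+n+1}\Big(1,\frac1n\Big)\quad(1\le n\le d),\qquad V_{d+1}=(0,0).
\end{equation}
The strong type bound holds at every point of this line except $V_1$. When $d\le s+1$, and in particular when $d=2$, Theorem \ref{thmBourgain} does not need the transversality assumption; see Remark \ref{remTrans}.

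For circles, $(m,s)=(3,1)$, this gives a new proof of the theorems of Schlag, Lee, and Lee--Zhao. For ellipses, $(m,s)=(5,3)$. Thus the elliptic maximal function maps $L^p(\RR^2)$ to $L^q(\RR^2)$ exactly on the closed triangle with vertices $(0,0)$, $(\frac14,\frac14)$, $(\frac29,\frac19)$, with $(\frac14,\frac14)$ removed. (On the whole plane, translation invariance forces $q\ge p$.)

\subsection{A testing theorem for measures on curves}
Both theorems come from an estimate in which neither $\Phi$ nor any non-concentration hypothesis appears.

\begin{defn}
Let $k\ge1$. A set $\cF\subset C^{k+1}([0,1])$ is \emph{$k$-cinematic} with constant $K$ if every difference $g$ of two elements of $\cF$ satisfies
\begin{equation}\label{cin}
|g^{(k+1)}(t)|\le K\sum_{i=0}^k|g^{(i)}(t)|,\qquad t\in[0,1].
\end{equation}
The \emph{plank} with center $\gamma\in\cF$, base interval $I\subset[0,1]$, and width $w>0$ is
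\[
B_I(\gamma,w)=\{\tilde\gamma\in\cF\colon \sup\nolimits_I|\tilde\gamma-\gamma|\le w\}.
\]
When $I=[0,1]$ we write $B(\gamma,w)$, and call this a ball.
\end{defn}

Polynomials of degree at most $k$ are $k$-cinematic, as is a small piece of any $(k+1)$-dimensional cinematic family. Define $A_If(\gamma)=\int_If(t,\gamma(t))\,dt$ and $A=A_{[0,1]}$.

\begin{thm}\label{thmTest}
Let $\cF$ be $k$-cinematic, let $\mu$ be a Borel measure on $\cF$, and let $\frac{k+2}2<p<q<\infty$. Then
\begin{equation}\label{testing}
\|A\|_{L^p(\RR^2)\to L^q(\mu)}\sim\sup_{I,\gamma,w}\frac{|I|\,\mu(B_I(\gamma,w))^{1/q}}{(w|I|)^{1/p}},
\end{equation}
with constants depending only on $k,K,p,q$. The same holds with the Lorentz space $L^{p,q}$ in place of $L^p$.
\end{thm}

Thus it suffices to test $A$ on characteristic functions of curvilinear rectangles. This is analogous to Adams' trace theorem for Riesz potentials \cite{Adams}. Earlier estimates of this kind concern special classes of measures: see Gressman \cite{Gr} for Lebesgue measure on polynomials, and Ham, Ko, and Lee \cite{HKL} for fractal measures on circles.

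\subsection{A two-ends estimate for collections of plane curves}
The threshold $\frac{k+2}2$ comes from the following incidence bound.

\begin{thm}\label{thmTwoEnds}
Let $k,K\ge1$ and $\sigma,\eps,\delta,\lambda>0$. Let $F$ be a finite, non-empty $k$-cinematic set with constant $K$, such that every ball of radius $\rho\ge\delta$ contains at most $K\rho/\delta$ elements of $F$. For each $\gamma\in F$, let $Y(\gamma)\subset[0,1]$ be a measurable set with
\[
|Y(\gamma)|\ge\lambda,\qquad |Y(\gamma)\cap J|\le K|J|^\sigma|Y(\gamma)|\quad\text{for all intervals }J.
\]
Then
\begin{equation}\label{twoEnds}
\Big|\bigcup_{\gamma\in F}\{(t,y)\colon t\in Y(\gamma),\ |y-\gamma(t)|\le\delta\}\Big|\ge c\,\lambda^{\frac{k+2}2}\,\delta\,(\#F)^{1-\eps},
\end{equation}
where $c>0$ depends only on $k,K,\sigma,\eps$.
\end{thm}

Without the two-ends condition on $Y(\gamma)$, the sharp power of $\lambda$ for smooth families is $k+1$; this is the content of the main estimate in \cite{Zahl}. The power $\frac{k+2}2$ is the smallest one that works for every $\sigma>0$; see Appendix \ref{appEx}. The case $k=1$ is a form of the two-ends Furstenberg inequality, proved by Wang and Wu \cite{WW} for lines and by O'Regan, Wu, and Yi \cite{OWY} for transversal curves.

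\subsection{Main ideas, and a sketch of the proof}
As in \cite{Zahl}, we lift curves to their jets and sort configurations by their order of tangency. In place of polynomial partitioning we use entropy. Choose a random curve $\gamma$ and a random $t\in Y(\gamma)$. Let $G(a_0,\dots,a_k,r)$ be the entropy, to base $N=\#F$, of the data consisting of $t$ to precision $N^{-r}$ and each $\gamma^{(i)}(t)$ to precision $N^{-a_i}$. In the limit $N\to\infty$, the function $G$ is Lipschitz and submodular. Such branching functions are standard in the study of Furstenberg sets \cite{OS,RW}, and a submodular version with several parameters was used for lines by Cohen, Pohoata, and Zakharov \cite{CPZ}.

Planks correspond to the plane $a_i=a-ir$. We show that submodularity gives $G$ a full gradient at almost every point of this plane. Near such a point we can isolate a pair $(\gamma^{(i)},\gamma^{(i+1)})$, which behaves like the height and slope of a line. The Furstenberg set theorem for lines, due to Ren and Wang \cite{RW} and building on work of Orponen and Shmerkin \cite{OS}, then relates $\partial_iG$ to $\partial_{i+1}G$. This is the only deep external input. Integrating these relations along a suitable path gives Theorem \ref{thmTwoEnds}.

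For $p>\frac{k+2}2$, Theorem \ref{thmTwoEnds} gains a power of $\lambda$ unless the sets $Y(\gamma)$ are essentially intervals. It follows that a level set of $A\chi_E$ is mostly covered by a few planks of a prescribed shape. Planks of different shapes or positions have small intersection, and this lets us sum over all scales without loss. In this last step we use a Whitney decomposition as in \cite{TVV}, an atomic decomposition as in \cite{KT}, and Christ's idea \cite{Christ} of deducing strong type bounds from the structure of near-extremizers.

\subsection{Paper organization}
Sections \ref{secG} and \ref{secTwoEnds} prove Theorem \ref{thmTwoEnds}. Sections \ref{secCover} and \ref{secTest} prove Theorem \ref{thmTest}, and Section \ref{secMax} deduces the upper bounds in Theorems \ref{thmKakeya} and \ref{thmBourgain}. The lower bounds are in Appendix \ref{appEx}, and two elementary lemmas about planks are in Appendix \ref{appGeom}.

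\subsection{Notation}
Implicit constants may depend on $k$, $K$, and the exponents (including small ones such as $\eps$). In statements about $M$ and $M_\delta$ they may also depend on $h,\Phi,\mathcal C_0,I_0$. The letters $C$ and $\eta$ denote large and small positive constants that may change from line to line. A constant $C$ in an exponent never depends on the small parameter that it multiplies. For $E\subset\RR^2$ we write $E_I=E\cap(I\times\RR)$. The coordinatewise maximum of two vectors is $P\vee P'$.

\section{Branching functions of jets}\label{secG}
In this section we are given a sequence of numbers $N\to\infty$. For each $N$ we have a $k$-cinematic family $\cF$, with constant independent of $N$, and a random pair $(\gamma,t)\in\cF\times[0,1)$. Put $t_r=N^{-r}\lfloor N^rt\rfloor$. Call $P=(a_0,\dots,a_k,r)$ \emph{admissible} if $0\le a_i-a_{i+1}\le r$ for all $i<k$. The admissible points are closed under $\vee$. For admissible $P$, let
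\[
Z(P)=\big(t_r,\ \lfloor N^{a_0}\gamma(t_r)\rfloor,\ \dots,\ \lfloor N^{a_k}\gamma^{(k)}(t_r)\rfloor\big).
\]
We assume that $Z(P)$ takes at most $N^{O_P(1)}$ values. For a discrete random variable $W$, let $\iota(W)$ be the random variable equal to $-\log_N\PP(W=w)$ on the event $W=w$. Its mean is the entropy $H(W)$.

\subsection{Passing to the limit}
\begin{lem}\label{lemG}
After passing to a subsequence and conditioning on events of probability $N^{-o(1)}$, there are functions $G$ and $T$ such that $\iota(Z(P))\to G(P)$ in probability and in mean, and $H(t_r\mid\gamma)\to T(r)$. The function $T$ is non-decreasing and $1$-Lipschitz, with $T(0)=0$. For admissible points:
\begin{itemize}
\item[(a)] $0\le G(P')-G(P)\le|P'-P|_1$ if $P\le P'$. In particular $G$ is Lipschitz.
\item[(b)] $G(P_1\vee P_2)-G(P_2)\le G(P_1)-G(P)$ if $P\le P_1$ and $P\le P_2$.
\item[(c)] $G(a_0,\dots,a_k,r')-G(a_0,\dots,a_k,r)\ge T(r')-T(r)$ if $r\le r'$.
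\end{itemize}
\end{lem}
\begin{proof}
Let $P$ be admissible and let $g$ be a difference of two curves. By \eqref{cin}, the vector $(N^{a_i}g^{(i)})_{i\le k}$ has derivative at most $O(N^r)$ times its length. Its length therefore changes by a bounded factor over time $O(N^{-r})$. Consequently, if $P\le P'$ then $Z(P')$ determines $Z(P)$ up to $O(1)$ possibilities, and $Z(P)$ determines $Z(P')$ up to $O(N^{|P'-P|_1})$ possibilities. Likewise $(Z(P_1),Z(P_2))$ determines $Z(P_1\vee P_2)$ up to $O(1)$ possibilities. We also note that if $W$ determines $W'$ up to $D$ possibilities, then
\begin{equation}\label{info}
\PP\big(\iota(W')>\iota(W)+\log_ND+\eta\big)\le N^{-\eta}.
\end{equation}

Pass to a subsequence along which the variables $\iota(Z(P))$, for rational $P$, converge jointly in law. Choose a point $(G(P))_P$ in the support of the limit, and condition on slowly shrinking neighborhoods of it. These events $\Omega$ have probability $N^{-o(1)}$. Since
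\[
\PP\big(\PP(\Omega\mid W)\le N^{-\eta}\,\big|\,\Omega\big)\le N^{-\eta}/\PP(\Omega),
\]
the conditioning changes each $\iota(Z(P))$ by $o(1)$ in probability. This gives convergence for rational $P$, and \eqref{info} extends it to all $P$ and proves (a). The bound on the number of values gives convergence in mean. A further subsequence defines $T$.

Item (b) is the submodularity of entropy. Item (c) follows from $H(t_{r'}\mid Z(P))\ge H(t_{r'}\mid\gamma,t_r)$, where $P=(a_0,\dots,a_k,r)$.
\end{proof}

\subsection{Differentiability}
We denote the standard basis of $\RR^{k+2}$ by $\bb_0,\dots,\bb_k,\bb_*$. Define
\[
P(a,r)=(a,a-r,\dots,a-kr,r),\qquad U(a,r)=G(P(a,r)),\qquad\Pi=\{P(a,r)\colon r>0\}.
\]
The half-plane $\Pi$ lies in the boundary of the admissible set. The directions pointing into that set form the cone $\cK=\{\xi\colon \xi_i-\xi_{i+1}\le\xi_*\text{ for }i<k\}$.

\begin{lem}\label{lemDiff}
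There is a measurable map $e=(e_0,\dots,e_k,e_*)\colon\Pi\to[0,1]^{k+2}$ and a sequence $\sigma_l\searrow0$ such that, for almost every $P\in\Pi$,
\begin{equation}\label{diff}
\lim_{l\to\infty}\frac{G(P+\sigma_l\xi)-G(P)}{\sigma_l}=e(P)\cdot\xi\qquad\text{for all }\xi\in\cK.
\end{equation}
\end{lem}
\begin{proof}
Let $G_\rho=\int G(\cdot+\rho\xi)\varphi(\xi)\,d\xi$, where $\varphi$ is a smooth probability density compactly supported in the interior of $\cK$. Fix a non-negative $\chi\in C_c^\infty(\Pi)$. For small $\rho$ and small $\xi\in\cK$, consider the $(k+2)\times(k+2)$ matrix
\[
S_{ij}=\int_\Pi\chi(P)\,\partial_i\partial_jG_\rho(P+\xi)\,dP.
\]
By Lemma \ref{lemG}(b), the integrand is non-positive when $i\ne j$. The vectors $w=P(k+1,1)$ and $w'=P(1,0)$ are tangent to $\Pi$, so integration by parts gives $Sw,Sw'=O_\chi(1)$. The entries of $w$ are positive, and the ratios $x_i=w_i'/w_i$ are distinct. The identity
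\[
-\sum_{i<j}S_{ij}w_iw_j(x_i-x_j)^2=w'\cdot Sw'-\sum_ix_i^2w_i(Sw)_i
\]
now shows that $\int\chi|\partial_i\partial_jG_\rho(\cdot+\xi)|=O_\chi(1)$ for $i\neq j$.

Thus $\xi\mapsto\partial_iG_\rho(\cdot+\xi)\in L^1(\chi)$ is Lipschitz near $0$ on the convex set $\cK\cap\{\xi_i=0\}$, uniformly in $\rho$. Letting $\rho\to0$, the same holds for $\partial_iG$ outside a null set of $\xi$. Let $e_i$ be the limit as $\xi\to0$. Every element of $\cK$ is the sum of an element of $\cK\cap\{\xi_i=0\}$ and a multiple of $w$, and translation is continuous in $L^1_{\rm loc}(\Pi)$. Hence $\nabla G(\cdot+\xi)\to e$ in $L^1_{\rm loc}(\Pi)$ as $\xi\to0$ in $\cK$, outside a null set.

Integrate from $\xi'$ to $\xi'+\sigma\xi$ for generic $\xi'\in\cK$, and let $\xi'\to0$. We find that the difference quotients in \eqref{diff} converge in $L^1_{\rm loc}(\Pi)$ as $\sigma\to0$. Along a suitable sequence they converge almost everywhere for every rational $\xi\in\cK$. Since $G$ is Lipschitz, this suffices.
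\end{proof}

Call $P(a,r)$ \emph{good} if \eqref{diff} holds there and $T'(r)$ exists. At such a point $e_*\ge T'(r)$, by Lemma \ref{lemG}(c). Call a line in $\Pi$ good if almost all of its points are good. In each direction, almost every line is good. Along a good line of slope $da/dr=v$ we have, almost everywhere,
\begin{equation}\label{chain}
\frac{dU}{dr}=e_*+\sum_{i=0}^k(v-i)e_i.
\end{equation}

\subsection{A constraint on the gradient}
We use the following form of \cite[Theorem 4.1]{RW}. It is obtained from the statement there by point-line duality and the usual extraction of a discrete non-concentrated set from a measure.

\begin{thm}[Ren--Wang]\label{thmRW}
Let $0<d_1\le1$, $0<d_2\le2$, and $\eps>0$. There is $\eta>0$ such that the following holds for small $\Delta>0$. Suppose that $\mathcal L\subset[-2,2]^2$ carries a probability measure giving mass at most $\Delta^{-\eta}\rho^{d_2}$ to every disc of radius $\rho\ge\Delta$. For each $(y,z)\in\mathcal L$, suppose that $S_{y,z}\subset[0,1]$ carries a probability measure giving mass at most $\Delta^{-\eta}\rho^{d_1}$ to every interval of length $\rho\ge\Delta$. Then the $\Delta$-covering number of $\{(x,y+zx)\colon(y,z)\in\mathcal L,\ x\in S_{y,z}\}$ is at least
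\[
\Delta^{\eps-\min\left(d_1+d_2,\ (3d_1+d_2)/2,\ 1+d_1\right)}.
\]
\end{thm}

\begin{lem}\label{lemLocal}
At a good point where $e_*>0$ and $e_{i+1}>0$, we have $e_i\ge\min(1,e_{i+1}+e_*)$. In particular, $e_0\ge\dots\ge e_k$ whenever $e_*>0$.
\end{lem}
\begin{proof}
Let $P$ be the point. Fix $\eta>0$, take $\sigma=\sigma_l$ with $l$ large, and put $\Delta=N^{-\sigma}$. Let
\[
P_1=P+\sigma(\bb_0+\dots+\bb_i+\bb_*)=(a_0,\dots,a_k,r).
\]
Then $a_i-a_{i+1}=r$, while all other consecutive differences equal $r-\sigma$. Condition on a value of $Z(P_1)$, and choose a curve $\gamma_0$ giving this value. For $x\in[0,1]$, let
\[
\phi(x)=N^{a_i}(\gamma-\gamma_0)^{(i)}(t_r+N^{-r}x).
\]
We have $|\phi(0)|,|\phi'(0)|\le1$. Moreover $|\phi''|\lesssim\Delta$. For $i+1<k$ this holds because $a_{i+1}-a_{i+2}=r-\sigma$, and for $i+1=k$ it follows from \eqref{cin} and $\sigma\le r$. So $\phi$ is within $O(\Delta)$ of the line $L(x)=\phi(0)+\phi'(0)x$. From now on let $x=N^r(t-t_r)$.

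Let $b,b'\in[0,1]$. Given $Z(P_1)$, and up to $O(1)$ possibilities in each direction:
\begin{itemize}
\item $Z(P_1+\sigma b(\bb_i+\bb_{i+1})+\sigma b'\bb_*)$ specifies $L$ to precision $\Delta^b$ and $x$ to precision $\Delta^{b'}$;
\item $Z(P_1+\sigma(\bb_i+\bb_*))$ specifies the point $(x,L(x))$ to precision $\Delta$.
\end{itemize}
All of these arguments of $Z$ lie in $P+\sigma\cK$. Apply \eqref{diff}, \eqref{info}, and Lemma \ref{lemG}. For large $N$, we obtain a value of $Z(P_1)$ such that the conditional law has the following properties on an event $\Omega$ of probability at least $1/2$, for all $b$ in a finite $\eta$-net of $[0,1]$:
\begin{itemize}
\item the dyadic $\Delta^b$-square containing $L$ has probability at most $\Delta^{b(e_i+e_{i+1})-\eta}$;
\item given the $\Delta$-square containing $L$, the $\Delta^b$-interval containing $x$ has probability at most $\Delta^{be_*-\eta}$;
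\item the $\Delta$-square containing $(x,L(x))$ has probability at least $\Delta^{e_i+e_*+\eta}$.
\end{itemize}
Keep the $\Delta$-squares of lines in which $\Omega$ has conditional probability at least $1/4$. These have total probability at least $1/4$. In each of them, keep the values of $x$ that occur on $\Omega$. The hypotheses of Theorem \ref{thmRW} hold with $d_1=e_*$, $d_2=e_i+e_{i+1}$, and $O(\eta)$ in place of $\eta$. The resulting set of points has covering number $O(\Delta^{-e_i-e_*-\eta})$. Letting $\eta\to0$, we get
\[
e_i+e_*\ge\min\big(e_*+e_i+e_{i+1},\ \tfrac12(3e_*+e_i+e_{i+1}),\ 1+e_*\big).
\]
The first entry exceeds the left side, and the other two give the lemma.
\end{proof}

\subsection{Choosing a path}
Fix $\tau\in(0,1]$ and set
\[
n=\min(k,\lfloor1/\tau\rfloor),\qquad v_0=\frac{n(1-\tau)}2,\qquad \kappa=\frac{1-n\tau}{n+1}.
\]
We assign to each good point a \emph{speed} $v(P)\in\{v_0,n,n+1,\dots,k\}$. It is the largest $j>n$ with $e_j>0$, if there is one. Otherwise it is $n$ if $e_n>\kappa$, and $v_0$ if $e_n\le\kappa$.

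\begin{lem}\label{lemRate}
At a good point with $e_*\ge\tau$ and speed $v$, we have $\sum_i(v-i)e_i\ge v-\frac k2(1-\tau)$.
\end{lem}
\begin{proof}
Suppose that $v=j\ge n$. Then $e_i=0$ for $i>j$. For $i<j$, Lemma \ref{lemLocal} gives $e_i\ge\frac{1+\tau}{j+1}$. Indeed, if $j>n$ then $e_i\ge\tau$ and $j\tau>1$, while if $j=n$ then $e_i\ge\kappa+\tau=\frac{1+\tau}{n+1}$. The sum is therefore at least $\frac j2(1+\tau)=j-\frac j2(1-\tau)$.

Suppose that $v=v_0$. It is enough to show that the sum is non-negative. Since $v_0\ge\frac{n-1}2$, the partial sums $\sum_{i\le j}(v_0-i)$ are non-negative for $j<n$. The $e_i$ are non-increasing and vanish for $i>n$, so summation by parts gives
\[
\sum_i(v_0-i)e_i\ge\tfrac n2\big((1-n\tau)e_{n-1}-(1+\tau)e_n\big).
\]
This is non-negative if $e_n=0$. If $0<e_n\le\kappa$, then $e_{n-1}\ge e_n+\tau$, and the bracket is at least $\tau(n+1)(\kappa-e_n)\ge0$.
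\end{proof}

\begin{lem}\label{lemPath}
Let $0\le r_0<r_1$, $a_1\in\RR$, and $\eta>0$. There is a polygonal path $P(a(r),r)$, $r_0\le r\le r_1$, made of segments of good lines, such that $a_1-\eta\le a(r_1)\le a_1$, $0\le a'\le k$, and $a'(r)=v(P(a(r),r))$ outside a set of measure at most $\eta$.
\end{lem}
\begin{proof}
\noindent\textbf{Step 1: Persistence of the speed.}
Let $P_r$ denote the points of a good line of integer slope $j\ge n$. Let $\rho<\rho'$, and suppose that $P_\rho$ and $P_{\rho'}$ are good. Suppose that $v(P_{\rho'})=j$, and that the speed is at most $j$ at $P_\rho$ and almost everywhere between the two points. We claim that $v(P_\rho)=j$.

For $\rho\le r\le\rho'$, put $Q_r=P_{\rho'}\vee P_r$. By Lemma \ref{lemG}(a,b),
\[
0\le G(Q_{r-\sigma})-G(Q_r)\le G\Big(P_r+\sigma\sum_{j<i\le k}(i-j)\bb_i\Big)-G(P_r).
\]
For almost every $r$ the right side is $o(\sigma)$ along $\sigma=\sigma_l$, because $e_i(P_r)=0$ for $j<i\le k$. Hence $G(Q_\rho)=G(P_{\rho'})$.

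Let $\xi=\bb_j+\dots+\bb_k\in\cK$. The points $P_\rho\le Q_\rho$ agree in coordinates $j,\dots,k$. Using (a) and then (b),
\[
G(P_{\rho'}+\sigma\xi)-G(P_{\rho'})\le G(Q_\rho+\sigma\xi)-G(Q_\rho)\le G(P_\rho+\sigma\xi)-G(P_\rho).
\]
Thus $e_j(P_{\rho'})\le e_j(P_\rho)$, which proves the claim.

\medskip\noindent\textbf{Step 2: Construction.}
We build the path from $r_1$ downwards, starting on a good line of slope $v_0$. Suppose that the current segment has slope $j$ and starts at $r'$. Let $r''$ be the essential supremum of those $r\in(r_0,r')$ where the speed on this line exceeds $j$, with $r''=r_0$ if they form a null set. The speed equals $j$ almost everywhere on $(r'',r')$. This follows from Step 1 if $j\ge n$, and from the minimality of $v_0$ otherwise.

If $r''=r_0$, we are done. If not, continue to a good point within $\eta/k$ of $r''$ whose speed $j'$ exceeds $j$. By avoiding a null set, we can ensure that the line of slope $j'$ through this point is good. Switch to that line. The slope increases at each switch, so there are at most $k$ switches.
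\end{proof}

\section{From branching functions to the two-ends estimate}\label{secTwoEnds}
Define the Lipschitz function $\Psi(r)=\inf_{a\le0}\big(U(a,r)-a\big)$.

\begin{prop}\label{propPsi}
If $T(r)>0$ for all $r>0$, then $\Psi(r)\ge\Psi(0)+T(r)-\frac k2(r-T(r))$ for all $r\ge0$.
\end{prop}
\begin{proof}
\noindent\textbf{Step 1: Scales where $T'>0$.}
Integrate \eqref{chain} along the path from Lemma \ref{lemPath}, with $a_1\le0$. Use Lemma \ref{lemRate} where $T'\ge\tau$ and the Lipschitz bound elsewhere, and let $\eta\to0$. The path stays in $\{a\le0\}$, so
\[
\Psi(r_1)-\Psi(r_0)\ge\big(\tau-\tfrac k2(1-\tau)\big)(r_1-r_0)-C\,|\{r\in[r_0,r_1]\colon T'(r)<\tau\}|.
\]
Apply this at density points of $\{T'\ge\tau\}$, for rational $\tau$. We obtain
\begin{equation}\label{goodScales}
\Psi'\ge T'-\tfrac k2(1-T')\qquad\text{almost everywhere on }\{T'>0\}.
\end{equation}

\noindent\textbf{Step 2: The remaining scales.}
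Let $S$ be the support of the measure $dT$. We claim that
\begin{equation}\label{badScales}
\Psi(r_0+\rho)\ge\Psi(r_0)-\tfrac k2\rho\qquad\text{for } r_0\in S,\ \rho>0.
\end{equation}
By continuity we may assume that $r_0>0$, that $T'(r_0)>0$, and that the line $r=r_0$ is good. Then $e_0\ge\dots\ge e_k$ almost everywhere on this line.

Fix $a$ and let $Q_b=P(a,r_0+\rho)\vee P(b,r_0)$. We have $Q_{a-k\rho}=P(a,r_0+\rho)$ and $Q_a\ge P(a,r_0)$. For $a-j\rho<b<a-(j-1)\rho$, only the coordinates $j,\dots,k$ of $Q_b$ vary, and they agree with those of $P(b,r_0)$. By Lemma \ref{lemG}(b), for almost every such $b$,
\[
\frac d{db}G(Q_b)\le\sum_{i=j}^ke_i(P(b,r_0))\le\frac{k+1-j}{k+1}\,\partial_bU(b,r_0).
\]
Integrating over $a-k\rho\le b\le a$ gives
\[
U(a,r_0+\rho)\ge\frac1{k+1}\sum_{j=0}^kU(a-j\rho,r_0),
\]
which implies \eqref{badScales}.

\medskip\noindent\textbf{Step 3: Conclusion.}
Let $\Lambda(r)=\Psi(r)-T(r)+\frac k2(r-T(r))$. By \eqref{goodScales} and \eqref{badScales}, $\Lambda'\ge0$ almost everywhere on $S$. By hypothesis $0\in S$. On each component $(r_0,r_1)$ of $(0,\infty)\setminus S$ the function $T$ is constant, so \eqref{badScales} gives $\Lambda\ge\Lambda(r_0)$ there. Hence $\Lambda(r)\ge\Lambda(0)$.
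\end{proof}

\begin{proof}[Proof of Theorem \ref{thmTwoEnds}]
After a vertical dilation, $\delta=1$. Let $E$ be the union in \eqref{twoEnds}, and let $N=\#F$. If the theorem fails, there is a sequence of examples with
\begin{equation}\label{contra}
|E|=o\big(\lambda^{\frac{k+2}2}N^{1-\eps}\big).
\end{equation}
Since $|E|\ge\lambda$, we have $N\to\infty$ and $\lambda\ge N^{-2/k}$. We may assume that $\lambda=N^{-L+o(1)}$ for some $L\ge0$.

Choose $\gamma$ uniformly from $F$ and $t$ uniformly from $Y(\gamma)$, and apply Lemma \ref{lemG}. The conditioning increases probabilities by at most a factor $N^{o(1)}$. The hypotheses of the theorem therefore give
\[
T(r)\ge\sigma r,\qquad T(r)\ge r-L,\qquad U(a,0)\ge1+a\quad(a\le0),
\]
where the last bound uses Lemma \ref{lemJet}. By Proposition \ref{propPsi}, $U(0,r)\ge1+T(r)-\frac k2L$.

Fix $r=2k+3$ and let $Z=Z(P(0,r))$. Then
\[
H(\gamma\mid Z)=H(\gamma,t_r)-H(Z)\le\tfrac k2L+o(1).
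\]
By Markov's inequality, with probability $\gtrsim1$ the curve $\gamma$ has conditional probability at least $N^{-kL/2-\eps/2}$ given $Z$. In that case $\gamma$ belongs to a list of at most $N^{kL/2+\eps/2}$ curves determined by $Z$.

Call $t$ exceptional if some difference $g$ of two curves has $|g(t)|\le1$ and $\|g\|_\infty\ge N^r$. By Lemma \ref{lemJet}, the exceptional set has measure $O(N^{2-r/k})$, so its probability tends to $0$. If $t$ is not exceptional and $|g(t)|\le1$, then $\|g\|_{C^k}\lesssim N^r$. Thus $t$ and $\lfloor\gamma(t)\rfloor$ determine $Z$ up to $O(1)$ possibilities.

The law of $(\gamma,t)$ has density at most $N^{o(1)}/(N\lambda)$ with respect to counting measure times Lebesgue measure. We conclude that
\[
1\lesssim\frac{N^{kL/2+\eps/2+o(1)}}{N\lambda}\int_0^1\#\{\lfloor\gamma(t)\rfloor\colon t\in Y(\gamma)\}\,dt\le\frac{N^{\eps/2+o(1)}|E|}{N\lambda^{(k+2)/2}}.
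\]
This contradicts \eqref{contra}.
\end{proof}

The same paths give a gain for measures of dimension greater than one. We will use it to discard very fine scales.

\begin{lem}\label{lemHeavy}
Let $1<\theta\le2$ and $\eta_0=(\theta-1)/4$. Let $\mu$ be supported in a unit ball of a $k$-cinematic family, with $\mu(B(\gamma,\rho))\le\rho^\theta$ for all balls. For $N\ge2$, call $(\gamma,t)$ \emph{heavy} if the curves $\tilde\gamma$ for which $(\tilde\gamma,t)$ gives the same value of $Z(P(1,\frac12))$ have measure at least $N^{-1-\eta_0}$. Then the heavy pairs have $\mu\times dt$ measure $O(N^{-\eta})$, for some $\eta=\eta(k,K,\theta)>0$.
\end{lem}
\begin{proof}
Otherwise there is a sequence of examples, with $N\to\infty$, in which this measure is $N^{-o(1)}$. Choose a heavy pair at random and apply Lemma \ref{lemG}. The law has density at most $N^{o(1)}$ with respect to $\mu\times dt$, so $T(r)=r$ and $U(b,0)\ge\theta b$ for all $b$. Counting the heavy values of $Z$ gives $U(1,\frac12)\le\frac32+\eta_0$.

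Use Lemma \ref{lemPath} on $[0,\frac12]$, with $\tau=1$ and $a_1=1$. The speed $v$ is now an integer, $e_i=0$ for $i>v$, and $e_i=1$ for $i<v$ by Lemma \ref{lemLocal}. Hence \eqref{chain} equals $1+\frac12v(v+1)$. We have $\frac12v(v+1)\ge\max(v,2v-1)\ge\theta v-(\theta-1)$. Up to an arbitrarily small error, and with $b=a(0)$, it follows that
\[
U(1,\tfrac12)\ge\theta b+\tfrac12+\theta(1-b)-\tfrac12(\theta-1)=\tfrac32+2\eta_0.
\]
This is a contradiction.
\end{proof}

\section{From the two-ends estimate to coverings by planks}\label{secCover}
In this section $\cF$ is $k$-cinematic, $\theta>1$, and $\mu(B(\gamma,\rho))\le\rho^\theta$ for all balls. Our goal is the following description of level sets.

\begin{prop}\label{propCover}
Let $E\subset\RR^2$ be open with $|E|\le1$, and let $0<\lambda,\eps\le1$. Apart from a set of $\mu$ measure $O(\lambda)$, the set $\{A\chi_E\ge\lambda\}$ is covered by planks $B_J(\gamma,w)$ such that
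\begin{equation}\label{cover}
\sum w|J|^{-k/2}\lesssim\lambda^{-\frac{k+2}2-\eps}|E|,\qquad |J|\gtrsim\lambda^{1+\eps},\qquad E_J\ne\emptyset.
\end{equation}
Apart from a set of measure $O(\lambda)$, it is also covered by $O(\lambda^{-C})$ unit balls.
\end{prop}

Let $\phi$ be a smooth probability density supported in $[-1,1]$. Put $\phi_\delta=\delta^{-1}\phi(\cdot/\delta)$ and $\psi_\delta=\phi_{\delta/2}-\phi_\delta$, for $0<\delta\le\frac12$. All convolutions are in the vertical variable.

\begin{lem}\label{lemCover}
For $E,\lambda,\eps$ as above, the set $\{A(\phi_\delta*\chi_E)\ge\lambda\}$ is covered by planks satisfying \eqref{cover}, with an extra factor $\delta^{-\eps}$ in the first inequality.
\end{lem}
\begin{proof}
For each curve $\gamma$ in this set, there is a dyadic $\nu\in[\lambda/4,1]$ such that $Y=\{t\colon\phi_\delta*\chi_E(t,\gamma(t))\ge\nu\}$ has measure at least $\lambda_\nu=c\lambda/(\nu\log(2/\lambda))$. Let $E^\nu$ be the vertical $\delta$ neighborhood of $\{\phi_\delta*\chi_E\ge\nu\}$. Then $|E^\nu|\lesssim|E|/\nu$.

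Let $\sigma>0$ be small, and choose a dyadic interval $J$ maximizing $|J|^{-\sigma}|Y\cap J|$. Then $|Y\cap J|\ge|J|^\sigma\lambda_\nu$, so $|J|^{1-\sigma}\ge\lambda_\nu$ and $E_J\neq\emptyset$. After $J$ is rescaled to $[0,1]$, the set $Y\cap J$ satisfies the two-ends condition of Theorem \ref{thmTwoEnds}.

Consider the curves assigned to one pair $(\nu,J)$. Identify them with their rescaled jets in $\RR^{k+1}$, as in Lemma \ref{lemJet}, and use the dyadic grid there dilated by $\delta$. Let $F$ be a finite set of these curves with at most $2^j$ points in each grid cube of side $2^j\delta$, for $j\ge0$. Theorem \ref{thmTwoEnds} gives
\[
\delta(\#F)^{1-\sigma}\big(|J|^{\sigma-1}\lambda_\nu\big)^{\frac{k+2}2}\lesssim|E^\nu_J|/|J|.
\]
In particular $\#F\lesssim(\lambda\delta)^{-C}$, and so
\begin{equation}\label{oneJ}
\delta(\#F)|J|^{-k/2}\lesssim(\lambda\delta)^{-C\sigma}(\nu/\lambda)^{\frac{k+2}2}|E_J^\nu|.
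\end{equation}
Take $F$ maximal. Each curve assigned to $(\nu,J)$ then lies in a cube of side $2^j\delta$ containing exactly $2^j$ points of $F$. The maximal such cubes are disjoint, so their side lengths add up to at most $\delta\#F$. Each of them lies in a plank with base $J$ and comparable width. Now sum \eqref{oneJ} over $J$ and $\nu$. Only $O(\log(2/\lambda))$ values of $|J|$ and of $\nu$ occur, so the lemma follows when $\sigma$ is small.
\end{proof}

The next lemma is an $L^2$ estimate for lines on intervals of length about $\delta^{1/2}$. A similar splitting of scales is used in \cite{Xie}.

\begin{lem}\label{lemSmooth}
There is $\eta>0$ such that $\int_B|A(\psi_\delta*f)|\,d\mu\lesssim\delta^\eta\|f\|_\infty$ for every unit ball $B$.
\end{lem}
\begin{proof}
Restrict $\mu$ to $B$; we may then assume that $\theta\le2$. Subtract the center of $B$ from every curve, and shear the plane accordingly. Now $\|\gamma\|_{C^{k+1}}\lesssim1$ on $B$, and we may assume that $|f|\le1$ and that $f$ is supported where $|y|\lesssim1$. Apply Lemma \ref{lemHeavy}, with $N$ defined by $\delta=N^{-1+\eta_0/2}$.

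Divide $[0,1]$ into intervals $I$ of length $\ell=N^{-1/2}$ (the last may be shorter), with left endpoints $t_I$. Put
\[
X_I(y,z)=\int_I(\psi_\delta*f)(t,y+z(t-t_I))\,dt.
\]
Plancherel's theorem in $y$ and in $z$, together with $\hat\psi_1(0)=0$, gives
\[
\|X_I\|_2^2=\int_I\int_\RR|\hat\psi_1(\delta\xi)|^2|\hat f(t,\xi)|^2\frac{d\xi}{|\xi|}\,dt\lesssim\delta\ell.
\]
Tile the $(y,z)$ plane by $N^{-1}\times N^{-1/2}$ boxes $Q$. The function $\psi_\delta*f$ is $O(1/\delta)$-Lipschitz in $y$. So if $(\gamma(t_I),\gamma'(t_I))\in Q$, then
\[
|A_I(\psi_\delta*f)(\gamma)|\le\inf_Q|X_I|+O(\ell/(N\delta)).
\]
Among these curves, those that are not heavy over $I$ have measure $O(N^{-1-\eta_0})$, because the remaining entries of $Z(P(1,\frac12))$ take $O(1)$ values. Also
\[
\sum_QN^{-1-\eta_0}\inf_Q|X_I|^2\lesssim\ell^2N^{1-\eta_0}\delta.
\]
Use Cauchy--Schwarz, sum over $I$, and add the contribution of the heavy pairs. The total is $O\big((N^{1-\eta_0}\delta)^{1/2}+(N\delta)^{-1}+N^{-\eta}\big)$, which is bounded by a positive power of $\delta$.
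\end{proof}

\begin{proof}[Proof of Proposition \ref{propCover}]
We begin with an observation. A union of balls whose radii add up to at most $R\ge1$ is covered by $O(R^C)$ unit balls and a set of measure at most $1/R$. Indeed, the balls of radius less than $R^{-2/(\theta-1)}$ have total measure at most $1/R$. There are at most $R^C$ others, and each is covered by $O(R^{k+1})$ unit balls.

Let $\kappa>0$ be small, and let $F_\delta=\{|A(\psi_\delta*\chi_E)|\ge\delta^\kappa\}$. Apply Lemma \ref{lemCover} at scales $\delta$ and $\delta/2$, with $\delta^\kappa$ and $\kappa$ in place of $\lambda$ and $\eps$. Since $B_J(\gamma,w)\subset B(\gamma,Cw|J|^{-k})$, the set $F_\delta$ is covered by balls whose radii add up to $O(\delta^{-C\kappa})$. The observation, Lemma \ref{lemSmooth}, and Chebyshev's inequality give
\[
\mu(F_\delta)\lesssim\delta^\kappa+\delta^{\eta-C\kappa}\lesssim\delta^\kappa,
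\]
once $\kappa$ is fixed small enough.

Choose a dyadic $\delta_0\sim\lambda^{1/\kappa}$ such that the sum of $\delta^\kappa$ over dyadic $\delta\le\delta_0$ is at most $\lambda/2$. The union of the corresponding sets $F_\delta$ has measure $O(\lambda)$. Since $E$ is open, outside this union we have
\[
A\chi_E\le\liminf_{j\to\infty}A(\phi_{2^{-j}}*\chi_E)\le A(\phi_{\delta_0}*\chi_E)+\lambda/2.
\]
Lemma \ref{lemCover}, with a smaller $\eps$, now gives \eqref{cover}. The last assertion follows from \eqref{cover} and the observation.
\end{proof}

\section{Proof of Theorem \ref{thmTest}}\label{secTest}
The lower bound in \eqref{testing} follows by testing on the set $\{t\in I,\ |y-\gamma(t)|\le w\}$. For the upper bound, put $\theta=q/p>1$ and $\alpha=p-1>k/2$. Call $w|I|^{-\alpha}$ the \emph{weight} of the plank $B_I(\gamma,w)$. After normalizing $\mu$, we may assume that
\begin{equation}\label{normal}
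\mu(B_I(\gamma,w))\le(w|I|^{-\alpha})^\theta\qquad\text{for all planks.}
\end{equation}

We will rescale repeatedly. Given $J\subset[0,1]$ and $w>0$, dilate $J$ to $[0,1]$, divide the vertical coordinate by $w$, and divide $\mu$ by $(w|J|^{-\alpha})^\theta$. This preserves \eqref{normal}, and replaces $K$ by $K|J|$. It also preserves the ratio
\[
\lambda^q\mu\{A_J\chi_E\ge\lambda\}\big/|E_J|^\theta,
\]
provided that $\lambda$ is replaced by $\lambda/|J|$. By first cutting $[0,1]$ into $O(1)$ pieces, we may assume that $K$ is small enough for Lemma \ref{lemInter} to apply. Throughout this section, $E$ and $E'$ are open sets of finite positive measure.

\subsection{A gain for separated intervals}
\begin{prop}\label{propBil}
There is $\eta_1>0$ such that if $I,I'\subset[0,1]$ are intervals at distance at least $\frac14$, then
\[
\mu\{\min(A_I\chi_E,A_{I'}\chi_E)\ge\lambda\}\lesssim\lambda^{\eta_1-q}|E|^\theta.
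\]
\end{prop}
\begin{proof}
We may assume that $\lambda\le1$, that the intervals are open, and, by a vertical rescaling, that $|E|=\lambda^p$. Fix small numbers $\eps\ll\kappa\ll1$. Apply Proposition \ref{propCover} to $E_I$ and to $E_{I'}$. We obtain two families of planks, whose bases meet $I$ and $I'$ respectively. In each family, the weights $\omega$ satisfy
\[
\sum\omega\,(|J|/\lambda)^{\alpha-k/2}\lesssim\lambda^{-\eps},\qquad\text{and hence}\qquad\sum\omega\lesssim\lambda^{-C\eps}.
\]
The planks with $\omega\le\lambda^\kappa$ have total measure $O(\lambda^{\kappa(\theta-1)-C\eps})$. There are $O(\lambda^{-2\kappa})$ others, and they have $|J|\lesssim\lambda^{1/2}$. By Lemma \ref{lemInter}, two of these from different families meet in a set of measure $O(\lambda^{\eta/2-C\eps})$, where $\eta$ does not depend on $\kappa$ or $\eps$. The measure we want is therefore
\[
O\big(\lambda+\lambda^{\kappa(\theta-1)-C\eps}+\lambda^{\eta/2-4\kappa-C\eps}\big).\qedhere
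\]
\end{proof}

\subsection{The structure of level sets}
\begin{prop}\label{propLevel}
Let $F_\lambda=\{A\chi_E\ge\lambda\}$. There are $\zeta\in(0,1)$ and $\eta>0$ with the following properties.
\begin{itemize}
\item[(A)] If $\lambda$ runs over a geometric progression of ratio $2$, then $\sum_\lambda\big(\lambda^q\mu(F_\lambda)\big)^\zeta\lesssim|E|^{\theta\zeta}$.
\item[(B)] Let $|E|=\lambda^p$ and $R\ge2$. Apart from a set of measure $O(R^{-\eta})$, the set $F_\lambda$ is covered by $O(R^C)$ planks of weight $O(1)$, whose bases satisfy $\lambda\lesssim|J|\lesssim R\lambda$.
\end{itemize}
\end{prop}
\begin{proof}
\noindent\textbf{Step 1: Whitney decomposition.}
A \emph{Whitney pair} consists of two non-adjacent dyadic intervals $I,I'\subset[0,1]$ of equal length whose parents are adjacent. The products $I\times I'$ tile the unit square up to a null set.

For a fixed curve, let $b_\ell$ be the largest value of $\min(A_I\chi_E,A_{I'}\chi_E)$ over Whitney pairs of length $\ell$. Expanding $(A\chi_E)^2$ over the tiling gives $A\chi_E\le6\sum_\ell b_\ell$. Also $b_\ell\le\ell$. Thus for any fixed $\kappa>0$, the set $F_\lambda$ is covered by the sets
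\[
F_\lambda(I,I')=\big\{\min(A_I\chi_E,A_{I'}\chi_E)\ge c\lambda(\lambda/|I|)^\kappa\big\},
\]
taken over Whitney pairs with $|I|\ge\lambda/24$. Rescale the convex hull of $I\cup I'$ and apply Proposition \ref{propBil}. If $\kappa$ is small, then
\begin{equation}\label{pair1}
\lambda^q\mu(F_\lambda(I,I'))\lesssim(\lambda/|I|)^{\eta_1/2}(|E_I|+|E_{I'}|)^\theta.
\end{equation}
Summing over the pairs gives $\lambda^q\mu(F_\lambda)\lesssim|E|^\theta$. Applying this last bound to $E_I$ and to $E_{I'}$, we also get
\begin{equation}\label{pair2}
\lambda^q\mu(F_\lambda(I,I'))\lesssim(|I|/\lambda)^{\kappa q}\min(|E_I|,|E_{I'}|)^\theta.
\end{equation}

\noindent\textbf{Step 2: Proof of (A).}
Normalize $|E|=1$. Choose $1<\theta'<\theta$ and $1/\theta'<\zeta<1$. If $\kappa$ is small enough, a geometric mean of \eqref{pair1} and \eqref{pair2} bounds their left side by $C(\lambda/|I|)^\eta\min(|E_I|,|E_{I'}|)^{\theta'}$. Summing first over $\lambda\le24|I|$, we obtain
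\[
\sum_\lambda\big(\lambda^q\mu(F_\lambda)\big)^\zeta\lesssim\sum_{I,I'}\min(|E_I|,|E_{I'}|)^{\theta'\zeta}.
\]
Since $\theta'\zeta>1$, it suffices to show that for $0<x\le1$ there are $O(1/x)$ Whitney pairs with $|E_I|,|E_{I'}|\ge x$.

Choose a set $S$ of $O(1/x)$ points that meets every interval $I$ with $|E_I|\ge x$. In a Whitney pair, the sibling of one of the intervals, say $I$, lies between the two. If this sibling meets $S$, then both children of the parent of $I$ meet $S$. Fewer than $\#S$ dyadic intervals have that property. Otherwise the sibling lies between two consecutive points of $S$, whose distance is between $|I|$ and $4|I|$. Each such parent or gap accounts for $O(1)$ pairs, so the count follows.

\medskip\noindent\textbf{Step 3: Proof of (B).}
By \eqref{pair1}, the pairs with $|I|\ge R\lambda$ contribute measure $O(R^{-\eta_1/2})$, and those with $|E_I|+|E_{I'}|\le|E|/R$ contribute $O(R^{1-\theta})$. Only $O(R\log R)$ pairs remain.

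For each of them, let $J$ be the convex hull of $I\cup I'$, and rescale with $w=C|J|^\alpha$. The image of $E_J$ has measure at most $1$, and $F_\lambda(I,I')$ lies in the corresponding level set at height $cR^{-2}$. Proposition \ref{propCover} covers that level set by $O(R^C)$ unit balls and a set of measure $O(R^{-2})$. The rescaling changed $\mu$ by a bounded factor, and unit balls correspond to planks with base $J$ and weight $O(1)$. Summing over the pairs proves (B).
\end{proof}

\subsection{The strong type bound}
Put $W_E=|E|^{-1/p}A\chi_E$. By Proposition \ref{propLevel}(A), $\|W_E\|_{L^q(\mu)}\lesssim1$. We claim that if $D=|E'|/|E|\ge1$, then
\begin{equation}\label{twoSets}
x^q\mu\{\min(W_E,W_{E'})\ge x\}\lesssim D^{-\eta}\qquad\text{for all }x>0.
\end{equation}
By a vertical rescaling we may take $x=1$. Apply (B) to $E$ at height $\lambda=|E|^{1/p}$, and to $E'$ at height $D^{1/p}\lambda$. By Lemma \ref{lemInter}, the measure in \eqref{twoSets} is $O\big(R^{-\eta}+R^C(RD^{-1/p})^\eta\big)$. Taking $R=2D^c$ with $c$ small proves the claim.

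Now sum over dyadic $x$. Bound the $(1-\zeta)$-th power of each term by \eqref{twoSets}, and sum the $\zeta$-th powers by (A). We find that $\|\min(W_E,W_{E'})\|_{L^q(\mu)}\lesssim D^{-\eta}$, and therefore
\begin{equation}\label{orth}
\|W_EW_{E'}\|_{L^{q/2}(\mu)}\lesssim D^{-\eta}.
\end{equation}

Let $f\ge0$ be a Borel function with $0<\|f\|_{L^{p,q}}<\infty$, and let $f^*$ be its decreasing rearrangement. For $n\in\mathbb Z$, choose an open set $E_n\supset\{f>f^*(2^{n+1})\}$ of measure $2^{n+2}$. Then $f\le\sum_nf^*(2^n)\chi_{E_n}$ everywhere. Hence $Af\le\sum_nc_nW_{E_n}$, where $c_n=|E_n|^{1/p}f^*(2^n)$ and $\sum c_n^q\sim\|f\|_{L^{p,q}}^q$.

Let $j=\lceil q\rceil\ge2$. Since $q/j\le1$, H\"older's inequality and \eqref{orth} give
\[
\int(Af)^qd\mu\lesssim\sum_{n_1\le\dots\le n_j}\int\prod_{i=1}^j(c_{n_i}W_{E_{n_i}})^{q/j}d\mu
\lesssim\sum_{n_1\le\dots\le n_j}2^{-\eta(n_j-n_1)}\prod_{i=1}^jc_{n_i}^{q/j}\lesssim\sum_nc_n^q.
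\]
As $L^p\subset L^{p,q}$, this proves Theorem \ref{thmTest}.\qed

\section{From Theorem \ref{thmTest} to Theorems \ref{thmKakeya} and \ref{thmBourgain}}\label{secMax}
We prove the upper bounds here. By monotone approximation it suffices to consider continuous $f\ge0$. By compactness we may work near a single point $(u_0,t_0)$.

\medskip\noindent\textbf{Step 1: Slicing.}
We extend the slicing argument of \cite{Zahl}, which corresponds to the case $n=1$ below. Fix $1\le n\le d$ and let $k=s+n-1$. At $u_0$, the space $\ker D\cJ^k_{t_0}$ has dimension $d-n$, and $D\Phi$ is injective on it by transversality. Hence there is a linear surjection $\pi\colon\RR^d\to\RR^{d-n}$ such that
\[
(x,z)=\big(\cJ^k_{t_0}(u),\ \pi\Phi(u)\big)
\]
are local coordinates. Restrict to a small box in these coordinates and to a short interval of $t$. The maps $x\mapsto\cJ_t^k(x,z)$ are then uniformly bi-Lipschitz. So after the interval is dilated to $[0,1]$, the functions $h(x,z;\cdot)$ with $z$ fixed form a $k$-cinematic family, uniformly in $z$. By Fubini's theorem, it is enough to prove bounds in $L^q(\pi^{-1}(z))$ that are uniform in $z$.

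\medskip\noindent\textbf{Step 2: The operator $M$.}
Let $n\ge2$. Choose a Borel map $v\mapsto x(v)$ that realizes the supremum in $Mf(v)$. Let $\mu$ be the image under this map of $n$-dimensional Lebesgue measure on $\pi^{-1}(z)$. Since $v=\Phi(x(v),z)$, every ball of radius $\rho$ has $\mu$ measure $O(\rho^n)$.

In jet coordinates at a point of $I$, the plank $B_I(\gamma,w)$ lies in a box with sides $O(\rho_i)$, where $\rho_i=\min(1,w|I|^{-i})$ and $0\le i\le k$. Covering the box by cubes of side $\rho_s$ gives
\begin{equation}\label{plankMeasure}
\mu(B_I(\gamma,w))\lesssim\prod_{i=s}^k\min(1,w|I|^{-i}).
\end{equation}
Up to a constant, this implies \eqref{normal} with $\theta=n$ and $p=s+\frac{n+1}2>\frac{k+2}2$. Theorem \ref{thmTest} shows that $M$ is bounded at the point $V_n$ of \eqref{vertices}.

When $n=2$, the product in \eqref{plankMeasure} is also at most $(w|I|^{-s})(w|I|^{-s-1})^{\theta-1}$ for $1<\theta\le2$. This is \eqref{normal} with $p=s+2-1/\theta$, and $p>s+1\ge\frac{k+2}2$. These exponents fill the segment $(V_1,V_2]$.

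The bound at $V_{d+1}$ is trivial. Interpolating the linearized operators gives the rest of the broken line, and H\"older's inequality gives the points above it. This proves the sufficiency in Theorem \ref{thmBourgain}.

The same bounds hold for $M_\delta$, uniformly in $\delta$. Indeed, after slightly enlarging $I_0$, we have $M_\delta f\lesssim M(\delta^{-1}\chi_{[-C\delta,C\delta]}*f)$, with the convolution taken vertically.

\medskip\noindent\textbf{Step 3: The operator $M_\delta$ near $V_1$.}
Let $n=1$, so that $k=s$, and let $x(v)$ realize the supremum in $M_\delta f(v)$. Choose $y$ uniformly from the ball of radius $C\delta$ in $\RR^{s+1}$, and let $\mu$ be the image of $dv$ times the law of $y$ under $(v,y)\mapsto x(v)+y$. Since $\nabla_xh\ne0$, the quantity $M_\delta f(v)$ is at most a constant times the mean of $Af(x(v)+y)$. Thus $\|M_\delta f\|_{L^q(\pi^{-1}(z))}\lesssim\|Af\|_{L^q(\mu)}$.

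A plank lies in a box whose shortest side is $O(w)$ and whose longest side is $O(D)$, where $D=w|I|^{-s}$. The values of $v$ that contribute to it have measure $O(D+\delta)$. Each contributes with probability $O(\min(1,w/\delta)\min(1,D/\delta))$. Hence, for $1<\theta<2$,
\[
\mu(B_I(\gamma,w))\lesssim D\min(1,w/\delta)\le\delta^{1-\theta}w^\theta|I|^{-s}.
\]
Apply Theorem \ref{thmTest} with $p=1+s/\theta>\frac{s+2}2$ and $q=\theta p$. We obtain
\begin{equation}\label{kink}
\|M_\delta\|_{L^p\to L^q}\lesssim\delta^{\frac1q-\frac1p}=\delta^{-\beta_0}.
\end{equation}
These exponents lie on the segment from $V_1$ to $X=(1,0)$, and approach $V_1$ as $\theta\to1$. Since $\|M_\delta\|_{L^1\to L^\infty}\le\delta^{-1}$, interpolation gives \eqref{kink} on all of $(V_1,X]$.

\medskip\noindent\textbf{Step 4: Interpolation.}
For $1\le n\le d$, the function $\beta_n$ is affine in $(\frac1p,\frac1q)$, vanishes at $V_n$ and $V_{n+1}$, and equals $1$ at $X$. Also $\beta_1=\beta_0$ on $[V_1,X]$. Steps 2 and 3 and the trivial bound at $(0,0)$ therefore give $\|M_\delta\|\lesssim\delta^{-\beta_n}$ at every non-critical point of the triangle $XV_nV_{n+1}$.

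Every other non-critical point lies vertically above a non-critical point of the broken line $V_{d+1}\cdots V_1X$. There H\"older's inequality gives the bound $O(1)$ if $p>s+1$, and $O(\delta^{-\beta_0})$ if $p<s+1$. In all cases $\|M_\delta\|\lesssim\delta^{-\beta(p,q)}$.\qed

\begin{rem}\label{remTrans}
Suppose that $2\le d\le s+1$. Then $p>s+1$ implies $p>\frac{m+1}2$, so we may take $n=d$ throughout Step 2. This involves no slicing. The testing conditions at $V_2,\dots,V_d$ and on $(V_1,V_2]$ all follow from \eqref{plankMeasure} by dropping factors. The examples below do not use transversality either. So in this case Theorem \ref{thmBourgain} holds for every submersion $\Phi$.
\end{rem}

\appendix
\section{Examples}\label{appEx}
\subsection{Lower bounds for $M$ and $M_\delta$}
Fix an interior point $u_0$ of $\mathcal C_0$. The functions $t\mapsto D_uh(u_0;t)\xi$, for $\xi\in\ker D\Phi(u_0)$, form an $s$-dimensional space. By the cinematic condition, no non-zero element vanishes on an interval. Hence the Wronskian of a basis is non-zero at some interior point $t_0$ of $I_0$.

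It follows that $\Phi$ restricts to a local diffeomorphism on the $d$-dimensional manifold $\Sigma=\{u\colon\cJ^{s-1}_{t_0}(u)=\cJ_{t_0}^{s-1}(u_0)\}$ near $u_0$. The quantities $z_i=\partial_t^ih(u;t_0)-\partial_t^ih(u_0;t_0)$, for $s\le i<m$, are local coordinates on $\Sigma$.

Let $f$ be the characteristic function of $\{|t-t_0|\le\ell,\ |y-h(u_0;t)|\le C\delta\}$, with $\ell$ small. By Taylor's theorem, $Mf$ and $M_\delta f$ are $\gtrsim\ell$ at $\Phi(u)$ whenever $u\in\Sigma$ satisfies $|z_i|\le c\min(1,\delta\ell^{-i})$ for all $i$. Both operator norms are therefore
\[
\gtrsim\ell\,(\delta\ell)^{-1/p}\prod_{i=s}^{m-1}\min(1,\delta\ell^{-i})^{1/q}.
\]
The choice $\ell=\delta^{1/(s+n)}$ gives $\delta^{-\beta_n}$ for $0\le n<d$, and $\ell\sim1$ gives $\delta^{-\beta_d}$. Both norms are clearly $\gtrsim1$.

Finally, let $f=\sum_\ell\ell^{-1}\chi_{R_\ell}$, summed over dyadic $\ell\in[\delta^{1/s},c]$, where
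\[
R_\ell=\{\ell\le t-t_0<2\ell,\ |y-h(u_0;t)|\le C\ell^s\}.
\]
Then $\|f\|_{s+1}\sim(\log1/\delta)^{1/(s+1)}$. The curves from $\Sigma$ show that $Mf$ and $M_\delta f$ are $\gtrsim\log1/\delta$ on a fixed neighborhood of $\Phi(u_0)$. So when $p=s+1$, both norms are $\gtrsim(\log1/\delta)^{s/(s+1)}$. This completes the proofs of Theorems \ref{thmKakeya} and \ref{thmBourgain}.

\subsection{The exponent in Theorem \ref{thmTwoEnds} is sharp}
Let $b$ be a large integer, $D=b^{k+1}$, and $\delta=1$. Let $F$ consist of the polynomials of degree at most $k$ with coefficients in
\[
\Big\{b^k\sum_{j<k}c_jD^j\colon c_j\in\{0,\dots,b-1\}\Big\}.
\]
An interval of length $\rho\ge1$ contains $O(\rho^{1/(k+1)})$ of these numbers. Thus $F$ satisfies the ball condition, and $\#F=D^k$. Let $n=\lfloor D^\sigma\rfloor$, and let each $Y(\gamma)$ be the union of the intervals $[l/n,l/n+1/D]$ for $0\le l<n$. The two-ends condition holds, with $\lambda=n/D$.

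Each number $n^k\gamma^{(i)}(l/n)$ has the form $b^k\sum_jc_jD^j$, with integers $c_j=O(n^kb)$. The terms with $j<i$ contribute $O(n^kD^i)$. So for fixed $l$, the values $\gamma^{(i)}(l/n)$ lie in $O((n^kb)^{k-i})$ intervals of length $D^i$. Over each interval of $Y(\gamma)$, the set $F$ is therefore covered by $O(n^CD^{k/2})$ planks of width $1$. The union in \eqref{twoEnds} has measure
\[
\lesssim n^CD^{k/2}\lambda\le D^{C\sigma}\lambda^{\frac{k+2}2}\#F.
\]
Hence any smaller power of $\lambda$ fails once $\sigma$ and $\eps$ are small.

\section{Geometric lemmas}\label{appGeom}
\begin{lem}\label{lemJet}
Let $g$ be a difference of two elements of a $k$-cinematic family, and let $t\in I\subset[0,1]$. Then
\[
\sup_I|g|\sim\max_{i\le k}|I|^i|g^{(i)}(t)|,\qquad\|g\|_{C^{k+1}}\sim\|g\|_\infty,\qquad|\{|g|\le1\}|\lesssim\|g\|_\infty^{-1/k}.
\]
In particular, planks with base $I$ are comparable to cubes in the coordinates $(|I|^i\gamma^{(i)}(t))_{i\le k}$, and $B_I(\gamma,w)\subset B(\gamma,Cw|I|^{-k})$.
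\end{lem}
\begin{proof}
By rescaling we may take $I=[0,1]$. Gronwall's inequality and \eqref{cin} give $\|g\|_{C^{k+1}}\lesssim\max_{i\le k}|g^{(i)}(t)|$. Together with the interpolation inequality $\|g\|_{C^k}\le\eps\|g\|_{C^{k+1}}+C_\eps\|g\|_\infty$, this proves the first two claims.

It follows that $[0,1]$ splits into $O(1)$ intervals, on each of which $|g^{(i)}|\gtrsim\|g\|_\infty$ for one fixed $i\le k$. The third claim is then the standard sublevel set estimate.
\end{proof}

\begin{lem}\label{lemInter}
Suppose that $K$ is small in terms of $k$, and that $\mu$ satisfies \eqref{normal} with $\theta>1$ and $\alpha>k/2$. Let $B,B'$ be planks of weight at most $\omega$, with bases $I,I'$, where $|I|\le|I'|$. Let $L$ be the length of the convex hull of $I\cup I'$. Then, for some $\eta=\eta(k,\alpha,\theta)>0$,
\[
\mu(B\cap B')\lesssim\omega^\theta(|I|/L)^\eta.
\]
\end{lem}
\begin{proof}
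Rescale so that $L=\omega=1$. Write $\ell=|I|$, and fix a small $\kappa>0$. We may assume that $\ell^\kappa\le\frac14$. Let $g$ be a difference of two elements of $B\cap B'$.

Suppose first that $|I'|\le\ell^\kappa$. Then one base contains $0$ and the other contains $1$. By Lemma \ref{lemJet},
\[
|g^{(i)}(0)|+|g^{(i)}(1)|\lesssim\ell^{\kappa(\alpha-k/2)}\qquad\text{for }0\le i\le k/2.
\]
These are at least $k+1$ Hermite interpolation conditions, so they control the norm of a polynomial of degree at most $k$. By \eqref{cin}, $g$ is within $O(K\|g\|_\infty)$ of such a polynomial in $C^k$. Since $K$ is small, $\|g\|_\infty\lesssim\ell^{\kappa(\alpha-k/2)}$. Thus $B\cap B'$ lies in a ball of this radius, and \eqref{normal} gives the claim.

Suppose now that $|I'|>\ell^\kappa$. Then $\|g\|_{C^k}\lesssim\ell^{-k\kappa}$. At a fixed $t\in I$ we also have $|g^{(i)}(t)|\lesssim\ell^{\alpha-i}$. Choose an interval $J\supset I$ in $[0,1]$ of length $\ell^{1/2}$, and use the coordinates $x_i(\gamma)=|J|^{i-\alpha}\gamma^{(i)}(t)$. By \eqref{normal}, a cube of side $\rho$ in these coordinates has measure $O(\rho^\theta)$. Our two bounds on $g$ give
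\[
|x_i(g)|\lesssim\ell^{|i-\alpha|/2-k\kappa},\qquad0\le i\le k.
\]
At most one index has $|i-\alpha|<\frac12$. So $B\cap B'$ is covered by $O(\ell^{-1/4})$ cubes of side $\ell^{1/4-k\kappa}$, and its measure is $O(\ell^{(\theta-1)/4-k\kappa\theta})$. The exponent is positive when $\kappa$ is small.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Adams} D. R. Adams. Traces of potentials arising from translation invariant operators. \emph{Ann. Scuola Norm. Sup. Pisa} 25, 1971.
\bibitem{Bour} J. Bourgain. Averages in the plane over convex curves and maximal operators. \emph{J. Analyse Math.} 47, 1986.
\bibitem{CGY} M. Chen, S. Guo, and T. Yang. A multi-parameter cinematic curvature. arXiv:2306.01606.
\bibitem{Christ} M. Christ. Quasiextremals for a Radon-like transform. arXiv:1106.0722.
\bibitem{CPZ} A. Cohen, C. Pohoata, and D. Zakharov. Lower bounds for incidences. \emph{Invent. Math.} 240, 2025.
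\bibitem{Cor} A. C\'ordoba. The Kakeya maximal function and the spherical summation multipliers. \emph{Amer. J. Math.} 99, 1977.
\bibitem{Erd} M. B. Erdo\u{g}an. Mapping properties of the elliptic maximal function. \emph{Rev. Mat. Iberoamericana} 19, 2003.
\bibitem{Gr} P. T. Gressman. $L^p$-improving properties of X-ray like transforms. \emph{Math. Res. Lett.} 13, 2006.
\bibitem{HKL} S. Ham, H. Ko, and S. Lee. Circular average relative to fractal measures. arXiv:2110.11185.
\bibitem{KT} M. Keel and T. Tao. Endpoint Strichartz estimates. \emph{Amer. J. Math.} 120, 1998.
\bibitem{LLO} J. Lee, S. Lee, and S. Oh. The elliptic maximal function. \emph{J. Funct. Anal.} 288, 2025.
\bibitem{Lee} S. Lee. Endpoint estimates for the circular maximal function. \emph{Proc. Amer. Math. Soc.} 131, 2003.
\bibitem{LZ} S. Lee and S. Zhao. The strong type endpoint estimate for the local spherical maximal function. arXiv:2610.27803.
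\bibitem{OWY} W. O'Regan, S. Wu, and G. Yi. Two-ends Furstenberg inequality for transversal families and applications to Fourier decay. arXiv:2607.08461.
\bibitem{OS} T. Orponen and P. Shmerkin. Projections, Furstenberg sets, and the $ABC$ sum-product problem. arXiv:2301.10199.
\bibitem{RW} K. Ren and H. Wang. Furstenberg sets estimate in the plane. arXiv:2308.08819.
\bibitem{Sch} W. Schlag. A generalization of Bourgain's circular maximal theorem. \emph{J. Amer. Math. Soc.} 10, 1997.
\bibitem{SS} W. Schlag and C. D. Sogge. Local smoothing estimates related to the circular maximal theorem. \emph{Math. Res. Lett.} 4, 1997.
\bibitem{TVV} T. Tao, A. Vargas, and L. Vega. A bilinear approach to the restriction and Kakeya conjectures. \emph{J. Amer. Math. Soc.} 11, 1998.
\bibitem{WW} H. Wang and S. Wu. Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities. arXiv:2411.08871.
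\bibitem{Wolff} T. Wolff. A Kakeya-type problem for circles. \emph{Amer. J. Math.} 119, 1997.
\bibitem{Xie} X. Xie. Falconer estimate for circular and cinematic Furstenberg problem. arXiv:2610.35213.
\bibitem{Zahl} J. Zahl. On maximal functions associated to families of curves in the plane. arXiv:2307.05894.
\end{thebibliography}
\end{document}
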